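# The secrecy capacity of memoryless channels with state is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates, even to within one bit, the secrecy capacity of a finite memoryless wiretap channel whose i.i.d. state is known to the encoder. This holds for strictly causal, causal and noncausal state information, and for every secrecy criterion from weak to perfect. We prove the same for the wiretap channel with two eavesdroppers, the two-user multiple access wiretap channel, and the three-user interference channel without secrecy. None of these capacities has a single-letter or finite-letter formula with computably bounded auxiliary alphabets.

## 1. Introduction

Chen, Oechtering, Skoglund and Luo [1] give inner and outer bounds for the multiple access wiretap channel with causal state information. They leave its capacity open. We show that this problem has no solution of the usual kind, even with one sender and even without a state.

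### Previous results

Secrecy alone [2] and encoder state information alone [3, 4] both have single-letter capacity formulas. For their combination, capacity is known only in special cases.

- For causal state information, lower bounds are due to Chia and El Gamal [5] and Han and Sasaki [6].
- For noncausal information, the benchmark lower bound is that of Goldfeld, Cuff and Permuter [7].
- The multiple access wiretap channel [1, 8] and the wiretap channel with several eavesdroppers [9] also have bounds that do not meet in general.

Whether such problems must have computable single-letter solutions is an old question; see Körner [10]. The known negative results are of three kinds.

- Particular inner bounds are not tight: Han–Kobayashi [11] and, recently, Marton [12]. This does not exclude a better formula.
- Capacity is uncomputable for channels with memory [13, 14], as is an entanglement-assisted zero-error capacity [15].
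- Exact feasibility is undecidable for network coding with arbitrarily many nodes [16] and for limits of entropy vectors with arbitrarily many variables [17].

To my knowledge, uncomputability was not known for the ordinary capacity or secrecy capacity of any classical finite memoryless model with a fixed number of terminals.

### New results

All channels below are memoryless, with finite alphabets and rational probabilities. Encoders may use private randomness, and the average error probability must vanish. Let $C$ denote one of the following.

- **(A)** The secrecy capacity of a wiretap channel with i.i.d. state known to the encoder.
- **(B)** The secrecy capacity of a wiretap channel with two non-colluding eavesdroppers and no state.
- **(C)** The secrecy sum capacity of a two-user multiple access wiretap channel with no state.
- **(D)** The sum capacity of a three-user interference channel, with no secrecy requirement.

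The model of [1] contains both (C) and the causal case of (A).

**Theorem 1.** For each of (A)–(D), there is an algorithm that maps a Turing machine $\mathcal M$ to a channel and a rational number $R^*$ such that
$$C=R^*\ \text{ if $\mathcal M$ halts},\qquad C<R^*\ \text{ otherwise}.$$
Achievability holds with perfect secrecy, $I(M;Z)=0$, and in (A) with strictly causal state information. The upper bounds hold with weak secrecy, $I(M;Z)=o(n)$, and in (A) with noncausal state information.

A *bounded formula* is an algorithm that turns a channel into a finite maximum of optimization problems
$$\max\{f(q): q\text{ in a finite probability simplex},\ g_1(q)\ge0,\dots,g_j(q)\ge0\}.$$
Here $f$ and the $g_i$ are built from rational constants, entries of $q$ and entropies of its marginals, using $+,-,\times,\min,\max$. This allows Markov and independence constraints. It also allows any number of letters and any auxiliary alphabet sizes computable from the channel.

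**Corollary 2.** In each of (A)–(D):

1. No algorithm produces, for every channel, a sequence of upper bounds converging to $C$.
2. No algorithm approximates $C$ within a fixed additive constant.
3. No bounded formula equals $C$ for all channels.

For example, the bound of [7] has bounded auxiliary alphabets. It is therefore strictly suboptimal for some channel, and so is each of its finite-letter extensions.

Our alphabets grow with $\mathcal M$. We do not exclude formulas with unbounded auxiliary alphabets, such as the logical characterizations of [18]. We make no claim about two-user interference channels or two-receiver broadcast channels.

### The external input

We use one deep theorem, due to Bowen, Chapman, Lubotzky and Vidick. Let $K$ be a finite set of words in $g_1^{\pm1},\dots,g_d^{\pm1}$, and let $\mathcal G$ be a family of subsets of $K$. Given permutations $g_1,\dots,g_d$ of a nonempty finite set, call a point $x$ *good* if $\{w\in K:wx=x\}\in\mathcal G$.

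**Theorem 3** ([19, Theorems 7.3 and 7.4], [20]). From $\mathcal M$ one can compute $(d,K,\mathcal G)$ with the following properties. If $\mathcal M$ halts, some finite action has only good points. Otherwise there is $\lambda>0$ such that, in every finite action, at least a fraction $\lambda$ of the points are not good.

In the language of [19], take $K$ to be the union of the word sets of the subgroup test. Take $\mathcal G$ to be the subsets passing every challenge of positive probability.

Section 2 turns Theorem 3 into a problem about wiring bits together so that certain parities remain independent. Section 3 proves an entropy inequality whose near-equality cases must resemble such a wiring. Section 4 builds channels on which rate $R^*$ forces near-equality.

## 2. An undecidable wiring problem

A *mode system* consists of an integer $k$ and two nonempty families $\mathcal A,\mathcal B$ of nonempty subsets of $[k]$, called left and right *modes*. We require $\mathcal B$ to contain all singletons and pairs.

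Take $n$ left vertices and $n$ right vertices, each with $k$ *ports*. A *wiring* is a partial map $\pi$ from right ports to left ports. Attach an indeterminate $y_i$ over $\mathbb F_2$ to each left port $i$, and attach $y_{\pi(u)}$ to each $u\in\operatorname{dom}\pi$.

A *conflict* is a nonempty set of vertices, each given one mode of its own side, such that all chosen right ports are wired and the indeterminates on all chosen ports sum to zero. Its *size* is the number of vertices. Two ports with the same image give a conflict consisting of one or two right vertices.

**Proposition 4.** From $\mathcal M$ one can compute a mode system with the following properties.

- (a) If $\mathcal M$ halts, then for some $n_0\ge1$ there is a bijective wiring on $n_0+n_0$ vertices with no conflict.
- (b) Otherwise there are $L\ge2$ and $\gamma>0$ such that, for every $n$, every wiring with no conflict of size at most $L$ leaves at least $\gamma n$ right ports unwired.

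### Proof, part 1: forbidden subgraphs

A *graph* here is a finite bipartite multigraph whose edges have types in $\{0,\dots,d\}$, with at most one edge of each type at each vertex. It is *full* if every vertex has every type.

In a full graph, let $g_a$ act on right vertices by following type $a$ and then type $0$. Each word thus specifies a walk, which may fail to exist in a graph that is not full. Let $\rho\ge2$ bound the lengths of the walks for $K$, and put $c=L=(d+2)^\rho$. A ball of radius $\rho$ has at most $c$ vertices.

A *labelled* graph has a label in $[c]^2$ on each edge, read as colours for its two ends. It is *consistent* if the edges at each vertex agree on the colour of that vertex.

Let $\mathcal H$ be the finite, computable family of connected labelled graphs, with at least one edge and at most $c$ vertices, of the following kinds:

1. inconsistent graphs;
2. consistent simple paths of length at most $\rho$ whose two ends have the same colour;
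3. consistent graphs with a right vertex $v$ from which all walks for $K$ exist, such that the set of words whose walks end at the colour of $v$ is not in $\mathcal G$.

A *covering* is a surjective graph map that preserves sides, types and labels and is bijective on the edges at each vertex.

**Claim 1.** If $\mathcal M$ halts, there is a full labelled graph $G$ no subgraph of which covers a member of $\mathcal H$.

Take two copies of an action with only good points. Join right $x$ to left $x$ by type $0$, and to left $g_ax$ by type $a$. Colour greedily with $c$ colours so that distinct vertices within distance $\rho$ have different colours, and label the edges accordingly.

A cover of a graph of kind 1 is inconsistent. A cover of a path contains a copy of that path, so the colouring excludes kind 2. In a cover of kind 3, the walks lift with their colours, and a lift of $v$ would not be good. This proves Claim 1.

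**Claim 2.** If $\mathcal M$ does not halt, a labelled graph on $n+n$ vertices with no subgraph in $\mathcal H$ is at least $\lambda n/(2c)$ edges short of full.

Such a graph is consistent. Suppose $e$ edges are missing. For all but $2ce$ right vertices $v$, every vertex within distance $\rho$ of $v$ has all types.

Complete the matching of each type arbitrarily, obtaining an action. For each such $v$, the absence of kind 2 shows that a walk for $K$ ends at the colour of $v$ exactly when it ends at $v$. The ball about $v$ is not of kind 3, so $v$ is good. Hence $2ce\ge\lambda n$, proving Claim 2.

### Proof, part 2: the modes

Assign distinct integers $\mu(e)\ge4$ to all edges of the disjoint union of the members of $\mathcal H$. Let $\mu^*$ be the largest, and put $h=c^2\mu^*+d$.

Let $[k]$ consist of $d+1$ ordered *bundles*, with bundle $a$ of size $h+a$. These sizes are distinct and lie in $[h,2h)$. Partition each bundle into $c^2$ *classes*, indexed by labels, each of size at least $\mu^*$.

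The *basic modes* are:

- on the left, all triples inside a bundle;
- on the right, all singletons, all pairs, and all triples not inside a bundle.

Each vertex $v$ of each member of $\mathcal H$ also contributes *pattern modes*. A pattern mode is a union of one set for each edge $e$ at $v$, taken from the bundle of the type of $e$.

- If $v$ is on the right, this set is the first $\mu(e)$ ports of the bundle.
- If $v$ is on the left, it may be any $\mu(e)$-subset meeting the class of the label of $e$.

**Proof of (a).** For each edge of $G$, of type $a$ and label $\alpha$, wire bundle $a$ at its right end bijectively to bundle $a$ at its left end. Send the first $\mu^*$ ports into class $\alpha$.

In a conflict, the chosen ports at the two ends of each edge must correspond under the wiring. A right mode meets a bundle in $0,1,2$ or at least $4$ ports. A left mode meets it in $0,3$ or at least $4$ ports. So the counts $1,2,3$ cannot occur, and no basic mode is used.

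Every edge with chosen ports therefore has $\mu(e)$ of them at each end, for a unique $e$. Its ends carry pattern modes of the ends of $e$, and it has the type of $e$. It also has the label of $e$: the chosen left ports lie in the class of its own label and meet the class of the label of $e$. A connected component of these edges thus covers a member of $\mathcal H$, contradicting Claim 1.

**Proof of (b).** Suppose $\pi$ has no conflict of size at most $L$. Then $\pi$ is injective. Let $z$ be the number of unwired ports on each side.

Consider a completely wired left bundle. Any three of its ports come from a single bundle of a single right vertex. Otherwise the triple and its preimages, grouped by vertex, form a conflict of size at most $4$. Hence the whole left bundle comes from a single right bundle.

At most $z$ left bundles are incompletely wired. So all but $(k+1)z$ right bundles have all their ports wired into completely wired left bundles. Such a right bundle is a disjoint union of preimages of left bundles. By the choice of sizes, it is matched to exactly one left bundle, of its own type.

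For each such match, draw an edge of that type. Label it by the class containing the image of the first port. The resulting graph is at most $(k+1)z$ edges short of full.

A subgraph in $\mathcal H$ would give a conflict of size at most $L$: use the pattern modes at its right vertices, and their images at its left vertices. Claim 2 now gives $z\ge\lambda n/(2c(k+1))$. ∎

## 3. A rigid entropy inequality

### Deficiency

Logarithms are in base 2. For a bit string $U$ of length $|U|$, define
$$D(U|Y)=|U|-H(U|Y).$$

Many observations below use a random *selection*, such as a set of positions or a list of modes. Selections are drawn independently of everything else and are known to the observer. We omit them from the notation: entropies are conditioned on them, and $|U|$ means expected length.

We use three standard facts.

**(D1)** We have $D\ge0$, the chain rule $D(U,U'|Y)=D(U|Y)+D(U'|U,Y)$, and
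$$D(U|Y,Y')=D(U|Y)+I(U;Y'|Y).$$
So deficiency is superadditive over disjoint substrings and increases under conditioning.

**(D2)** (Shearer's inequality.) If a selection $A$ contains each position with probability at most $p$, then $D(U_A|Y)\le pD(U|Y)$. To see this, expand by the chain rule and condition each term on all earlier bits.

**(D3)** Split the bits into groups. Independently for each group $\Gamma$, let $A_t$ contain one uniformly chosen bit of $\Gamma$ with probability $t$, and none otherwise. Then
$$\frac{d}{dt}D(U_{A_t}|Y)=\sum_\Gamma\frac1{|\Gamma|}\sum_{u\in\Gamma}D(U_u\mid Y,U_{A_t\setminus\Gamma}).$$
This follows by differentiating in each group's probability separately. The right side is nondecreasing in $t$, so $D(U_{A_t}|Y)$ is convex.

### Two linear channels

Fix the mode system of Proposition 4 and put $\theta=k/(4|\mathcal B|)$. Let $N=(S,X)$ with $S,X\in\mathbb F_2^{n\times k}$. The bits of $S$ sit on left ports and those of $X$ on right ports. Row $j$ is used at time $j$.

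Let $T_p$ contain each left port independently with probability $p$. Let $J_t$ contain, independently for each right vertex, one uniformly chosen port with probability $t$. Define two memoryless channels.

- $W=W(N)=(S_{T_{1/4}},X_{J_\theta})$.
- $V=V(N)$ draws an independent uniform mode at each of the $2n$ vertices and outputs the parity of the chosen bits at each vertex.

The singleton right modes make $X_{J_{4\theta}}$ a substring of $V$. By convexity, for every side variable $\Omega$,
$$D(X_{J_t}|\Omega)\le\frac{t}{4\theta}D(V|\Omega)\qquad(0\le t\le4\theta).\tag{1}$$

**Proposition 5.** For jointly distributed $(\Omega,S,X)$, put $\Delta=\max\{D(S|\Omega),D(V|\Omega)\}$.

- (a) We always have $D(W|\Omega)\le\theta n/4+\frac7{16}\Delta$.
- (b) If $\mathcal M$ does not halt, there is no sequence of distributions with $n\to\infty$, $\Delta=o(n)$ and $D(W|\Omega)\ge\theta n/4-o(n)$.

**Proof of (a).** The function $\Phi(p,t)=D(S_{T_p},X_{J_t}|\Omega)$ is convex in each variable, by the chain rule and (D3). We have $\Phi(1,t)\le\Delta+tn$, and (1) bounds $\Phi(0,t)$. Therefore
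$$\Phi(p,t)\le ptn+p\Delta+(1-p)\frac{t}{4\theta}\Delta\quad\text{on }[0,1]\times[0,4\theta].\tag{2}$$
Take $(p,t)=(1/4,\theta)$. ∎

**Proof of (b).** Suppose such a sequence exists. We show that, after suitable conditioning, most bits of $X$ are nearly copies or complements of single bits of $S$. This will produce a wiring that Proposition 4(b) forbids.

#### Step 1. Conditioning on a few bits

The function $ptn-\Phi(p,t)$ is concave in each variable. It is at least $-o(n)$ on the rectangle in (2), and at most $o(n)$ at $(1/4,\theta)$. A nonnegative concave function on an interval is at most four times its value at the quarter point. Applying this in each variable gives
$$\Phi(p,t)=ptn+o(n)\quad\text{uniformly on the rectangle}.$$

Now fix an integer $\ell\ge3$, to be chosen at the end, and put $p=1/\ell$ and $T=T_p$. All limits are taken with $\ell$ fixed. Write $\operatorname{avg}$ for the average over right ports $u$.

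Let $t\to0$ slowly enough that the uniform error above is $o(tn)$. By (D3) and convexity,
$$n\operatorname{avg}D(X_u|\Omega,S_T,X_{J_t})\ge\partial_t\Phi(p,t)\ge\frac{\Phi(p,t)-\Phi(p,0)}t=pn-o(n).$$
Replace $\Omega$ by $(\Omega,J_t,X_{J_t})$. This is the "pinning" device of [21]. It increases $\Delta$ by at most $tn$, so we now have
$$\Delta=o(n),\qquad\operatorname{avg}D(X_u|\Omega,S_T)\ge p-o(1).\tag{3}$$
The rest of the proof uses only (3).

Let $J$ be a fresh copy of $J_\theta$. Superadditivity and (1) give, for every side variable $Y$,
$$\theta n\operatorname{avg}D(X_u|\Omega,Y)\le D(X_J|\Omega,Y)\le I(X_J;Y|\Omega)+o(n).\tag{4}$$
By (D2),
$$I(X_J;S_T|\Omega)\le D(S_T|X_J,\Omega)\le pD(S|X_J,\Omega)\le p\theta n+o(n).$$
Let $Q$ be any function of $(\Omega,S,X)$ with $H(Q)=o(n)$. Apply (4) with $Y=(S_T,Q)$ and subtract (3). This gives
$$\operatorname{avg}I(X_u;Q|\Omega,S_T)=o(1).\tag{5}$$

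#### Step 2. Posterior means are nearly additive

Put $x_u=(-1)^{X_u}$ and $s_i=(-1)^{S_i}$. For a fixed set $A$ of left ports, define
$$m_u(A)=\mathbb E[x_u|\Omega,S_A].$$
Norms and inner products are in $L^2$, over a uniform $u$ and all other randomness. Write $a\approx b$ if $\|a-b\|\to0$.

A bit whose sign has mean $m$ has deficiency
$$\varphi(m)=\sum_{j\ge1}\frac{m^{2j}}{2j(2j-1)\ln2}.$$
The coefficients sum to one, and the first lies between $1/2$ and $3/4$. Hence
$$m^2/2\le\varphi(m)\le m^2-\tfrac14m^2(1-m^2).\tag{6}$$

Assign the left ports independently and uniformly to parts $T^1,\dots,T^\ell$. Each part has the law of $T$.

Fix the partition and two indices $a\ne b$. Draw $\widetilde X$ from the conditional law of $X$ given $(\Omega,S_{T^b})$, using fresh randomness. Then $(\Omega,\widetilde X)$ has the law of $(\Omega,X)$, and
$$I(\widetilde X;S_{T^a}|\Omega)\le I(S_{T^b};S_{T^a}|\Omega)\le D(S|\Omega)=o(n).$$
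Inequality (4) applies equally to $\widetilde X$, and gives $\operatorname{avg}D(\widetilde X_u|\Omega,S_{T^a})=o(1)$. By (6), this says $\mathbb E[m_u(T^b)|\Omega,S_{T^a}]\approx0$. Thus $\langle m_u(T^a),m_u(T^b)\rangle\to0$, and
$$0\le\Big\|x_u-\sum_a m_u(T^a)\Big\|^2=1-\ell\|m_u(T)\|^2+o(1).$$

On the other hand, (3) says $\mathbb E\varphi(m_u(T))\ge p-o(1)$. Together with (6), this forces
$$\|m_u(T)\|^2\to p,\qquad \mathbb E\big[m_u(T)^2(1-m_u(T)^2)\big]\to0.$$
Set $f(A)=x_um_u(A)$. The last expectation equals $\|f(T)^2-f(T)\|^2$. We conclude that
$$\sum_a f(T^a)\approx1,\qquad f(T)^2\approx f(T).\tag{7}$$

#### Step 3. One port decides whether $X_u$ is known

Fix $\omega=(u,\Omega,S,X)$ and regard $f$ as a function of $T$. Put $\sigma^2=p(1-p)$ and $\chi_i(T)=(\mathbf 1[i\in T]-p)/\sigma$. Expand $f=\sum_A\hat f(A)\prod_{i\in A}\chi_i$.

For $a\ne b$ we have $\mathbb E\chi_i(T^a)\chi_i(T^b)=-1/(\ell-1)$. Averaging over the partition therefore gives
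$$\mathbb E\Big(\sum_af(T^a)-1\Big)^2=(\ell\hat f(\varnothing)-1)^2+\sum_{A\ne\varnothing}\hat f(A)^2\Big[\ell+\ell(\ell-1)\Big(\frac{-1}{\ell-1}\Big)^{|A|}\Big].$$
The bracket vanishes for $|A|=1$ and is at least $1$ for $|A|\ge2$.

By (7) and Markov's inequality, outside a set of $\omega$ of probability $o(1)$, both $f^2-f$ and $f-g$ are $o(1)$ in $L^2(T)$, where
$$g=p+\sum_i\hat f(i)\chi_i.$$

We finish with the argument behind the Friedgut–Kalai–Naor theorem [22]. The function
$$g^2-g=(f^2-f)+(g-f)(g+f-1)$$
is $o(1)$ in $L^1$. It is bounded in $L^4$ by Hoeffding's inequality, since $\sum_i\hat f(i)^2\le1$. Hence it is $o(1)$ in $L^2$. Its components of degrees zero and two give
$$\sum_i\hat f(i)^2=\sigma^2+o(1),\qquad\sum_{i\ne j}\hat f(i)^2\hat f(j)^2=o(1).$$

So one index $i$ carries all but $o(1)$ of the first sum. Consequently $f$ is close to $\mathbf 1[i\in T]$ or to $2p-\mathbf 1[i\in T]$. The second is impossible because $f^2-f$ is small and $2p\notin\{0,1\}$.

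There is therefore a port $i(u)$, depending also on $(\Omega,S,X)$ but not on $T$, such that
$$m_u(T)\approx x_u\mathbf 1[i(u)\in T].\tag{8}$$

#### Step 4. The ports $i(u)$ avoid small sets

We claim that if $B$ is a set of left ports determined by $(\Omega,S,X,T)$, with $\mathbb E|B|=o(n)$, then $\Pr[i(u)\in B]\to0$.

Choose an integer $\kappa=o(n)$ with $\Pr[|B|>\kappa]\to0$. It suffices to treat the case where $B$ consists of the $\kappa$ ports with the largest fibres under $u\mapsto i(u)$. This set depends only on $(\Omega,S,X)$, and $Q=(B,S_B)$ has entropy at most $\log\binom{kn}{\kappa}+\kappa=o(n)$.

Let $T'$ be an independent copy of $T$, and set
$$\widetilde T=(T\setminus B)\cup(T'\cap B).$$
Given $\omega$, this set has the law of $T$, so (8) holds for it too.

By (5) and Pinsker's inequality, $\mathbb E[x_u|\Omega,S_T,Q]\approx m_u(T)$. Also $m_u(\widetilde T)$ is a bounded function of $(u,T,T',\Omega,S_T,Q)$. Hence
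$$\langle x_u-m_u(T),\,m_u(\widetilde T)\rangle\to0.$$
By (8), this inner product differs by $o(1)$ from
$$\Pr[i(u)\in\widetilde T\setminus T]=p(1-p)\Pr[i(u)\in B].$$
The claim follows.

#### Step 5. Extracting a wiring

Let $\Omega^*=(\Omega,T,S_T)$ and $b_i=\mathbb E[s_i|\Omega^*]$. By (D1) and (6),
$$\mathbb E\sum_{i\notin T}b_i^2\le2D(S|\Omega)=o(n).$$
Thus Step 4 applies to $B=\{i\notin T:|b_i|>\delta\}$ if $\delta\to0$ slowly enough.

Given $\omega$, the set $T\cup\{i(u)\}$ has the law of $T$ conditioned on the event $i(u)\in T$, which has probability $p$. So (8) gives $m_u(T\cup\{i(u)\})\approx x_u$.

Letting $\delta\to0$ slowly enough, we find that with probability $1-p-o(1)$ the port $i=i(u)$ satisfies
$$i\notin T,\quad|b_i|\le\delta,\quad|m_u(T)|\le\delta,\quad|m_u(T\cup\{i\})|\ge1-\delta.\tag{9}$$

For fixed $u$, $i$ and $\Omega^*$, the variable $s_i$ takes only two values, so we can write
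$$\mathbb E[x_u|\Omega^*,s_i]=m_u(T)+\beta(s_i-b_i).$$
If (9) holds at either value of $s_i$, then $|\beta|\ge(1-2\delta)/(1+\delta)$. It follows that
$$\big|\mathbb E[x_us_i|\Omega^*]\big|=\big|m_u(T)b_i+\beta(1-b_i^2)\big|\ge1-3\delta.\tag{10}$$

For each value of $\Omega^*$, let $\pi(u)$ be a port $i$ with $|\mathbb E[x_us_i|\Omega^*]|\ge1-3\delta$, whenever one exists. The expected number of unwired ports is at most $pkn+o(n)$. Also $D(V|\Omega^*)\le pkn+o(n)$.

For large $n$, we can therefore fix a value of $\Omega^*$ such that, under the conditional law,
$$(kn-|\operatorname{dom}\pi|)+D(V)\le3pkn.\tag{11}$$
Under this law, each $X_u+S_{\pi(u)}$ equals a constant except with probability at most $3\delta/2$.

#### Step 6. Removing conflicts

Take a maximal family of vertex-disjoint conflicts of $\pi$ of size at most $L$. Let $\nu$ be their number, and put $F=\max\{|\mathcal A|,|\mathcal B|\}$.

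With probability at least $F^{-L}$, the channel $V$ draws the modes of a given conflict at its vertices. The sum of those outputs is then a sum of at most $kL$ terms $X_u+S_{\pi(u)}$. It is constant with probability $1-o(1)$, so for large $n$ those outputs have deficiency at least $1/2$. Superadditivity gives $D(V)\ge\nu F^{-L}/2$. By (11), $\nu\le6pkF^Ln$.

Unwire all ports of right vertices in the family. The remaining wiring is injective, since a collision would be a conflict disjoint from the family. Next unwire all ports mapped to left vertices in the family. Together these steps remove at most $kL\nu$ ports.

Every vertex of a conflict is incident with a wire. So by maximality, no conflict of size at most $L$ remains. Proposition 4(b) now gives
$$\gamma\le p\,(3k+6k^2LF^L).$$
The constants $\gamma,k,L,F$ do not depend on $p=1/\ell$. Choosing $\ell$ large gives a contradiction. ∎

## 4. Proof of Theorem 1

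### The channels

All additions are over $\mathbb F_2$. The expression $\tau P$ means that each bit of $P$ is multiplied by an independent fair coin. Each receiver is told the selections, including the coins, used in its own output.

In each model we specify an integer $r$ and set $R^*=r+\theta/4$.

**(A)** The state $S$ is uniform. The input is $(X,P)$, where $P$ has two bits per use. Set
$$Y=(P,W),\qquad Z=V+\tau P,\qquad r=2.$$

**(B)** The input is $(S,X,P)$, where $P$ has $k$ bits per use. Let $P'$ consist of the first two bits of $P$ at each use. Set
$$Y=(P,W),\qquad Z_1=S+\tau P,\qquad Z_2=V+\tau P',\qquad r=k.$$

**(C)** User $i$ inputs $N_i=(S_i,X_i)$ and $P_i$. Here $P_1$ has two bits per use and $P_2$ has $k$. Set
$$Y=(P_1,P_2,W(N_1+N_2)),\qquad Z=(S_1+P_2,\ V(N_2)+P_1),\qquad r=k+2.$$

**(D)** User $i$ inputs $N_i=(S_i,X_i)$. Set
$$Y_1=S_1,\qquad Y_2=V(N_2),\qquad Y_3=W(N_1+N_2+N_3),\qquad r=k+2.$$

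### Achievability when $\mathcal M$ halts

Take the wiring of Proposition 4(a), and define the linear space
$$\Lambda=\{(S,X):X_u=S_{\pi(u)}\text{ for all }u\}.$$

If $N$ is uniform on a coset $\Lambda+(0,\xi)$, then $S$ is uniform. So is $V(N)$, for every choice of modes: absence of conflicts says exactly that its $2n_0$ parities are linearly independent on $\Lambda$.

For any $N$ in that coset, $W(N)$ reveals $\xi_u=X_u+S_{\pi(u)}$ whenever it shows both bits. This has probability $\theta/(4k)$ for each $u$. Across blocks of length $n_0$, we obtain a memoryless erasure channel for $\xi$ with capacity $n_0\theta/4$. An outer code for $\xi$ thus carries any rate below $\theta/4$.

**(A)** Send $X=0$ and $P=0$ in the first block. In each later block $b$, put fresh message bits in $P$ and send
$$X^{(b)}_u=S^{(b-1)}_{\pi(u)}+\xi^{(b)}_u.$$
This encoder is strictly causal. Given the message, the pairs $(S^{(b-1)},X^{(b)})$ are independent and uniform on their cosets. The last state block is uniform and independent of them. So the right parities in the first block give zeros in $Z$, and all other bits of $Z$ are jointly uniform given the message.

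**(B)** In each block, draw $N$ uniformly from $\Lambda+(0,\xi)$ and put fresh message bits in $P$. Each of $Z_1,Z_2$ is uniform given the message.

**(C)** User 1 draws $N_1$ uniformly from $\Lambda+(0,\xi)$, and user 2 draws $N_2$ uniformly from $\Lambda$. Each puts fresh message bits in $P_i$. Then $N_1+N_2\in\Lambda+(0,\xi)$, while $Z$ is uniform given the messages. This aligns the users' noise at the receiver, as in structured cooperative jamming [23].

**(D)** Users 1 and 2 restrict their blocks to $\Lambda$. Their block channels then have capacities $kn_0$ and $2n_0$. User 3 sends $(0,\xi)$, so the sum of the inputs lies in $\Lambda+(0,\xi)$.

In every case all rates below $R^*$ are achievable, with perfect secrecy in (A)–(C).

### A masking lemma

**Lemma 6.** Let $M,P,U$ be jointly distributed. Let $P'$ be a fixed substring of $P$ with $|P'|=|U|$, and put $Z=U+\tau P'$. Then
$$I(M;P)\le|P|-\tfrac12D(U|M,P)+I(M;Z).$$

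**Proof.** We have
$$H(Z|M)-H(P|M)\le H(Z|M,P)=|U|-D(U|M,P).$$
Therefore
$$I(M;P)-I(M;Z)\le|P|-D(P)+D(Z)-D(U|M,P).$$
The string $Z$ selects each bit of $(U,U+P')$ with probability $1/2$. By (D2),
$$D(Z)\le\tfrac12D(U,U+P')=\tfrac12D(P')+\tfrac12D(U|P')\le D(P)+\tfrac12D(U|M,P).$$
Substituting proves the lemma. ∎

### Converse

Take codes of total rate $R$ with vanishing error and, in (A)–(C), leakage $o(n)$. In each model we choose $\Omega$ and $N=(S,X)$ so that, with $\Delta$ as in Proposition 5,
$$nR\le rn-\tfrac12\Delta+D(W(N)|\Omega)+o(n).\tag{12}$$

In (A)–(C), let $M$ denote all messages, let $P$ denote all the $P$-inputs, and take $\Omega=(M,P)$. Fano's inequality gives
$$nR\le I(M;P)+I(M;W|P)+o(n)\le I(M;P)+D(W|\Omega)+o(n).$$
So in these models it suffices to show $I(M;P)\le rn-\Delta/2+o(n)$.

**(A)** The state is uniform and independent of $M$. Thus, even for a noncausal encoder,
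$$I(M;P)\le2n-I(S;P|M)=2n-D(S|\Omega).$$
Lemma 6 with $U=V$ supplies the required bound involving $D(V|\Omega)$.

**(B)** Apply Lemma 6 once with $U=S$ and once with $U=V$.

**(C)** Take $N=N_1+N_2$. Independence of the users and secrecy give
$$\begin{aligned}
I(M_2;P_2)&\le I(M_2;S_1+P_2|M_1)+H(S_1|M_1)\\
&\le o(n)+H(P_1|M_1)+kn-D(S_1|\Omega).
\end{aligned}$$
Adding $I(M_1;P_1)$ gives $I(M;P)\le rn-D(S_1|\Omega)+o(n)$. The same argument with the users exchanged gives $I(M;P)\le rn-D(V(N_2)|\Omega)+o(n)$.

Given $\Omega$, the inputs $N_1,N_2$ are independent. Adding an independent string cannot lower entropy, and $V$ is linear. Hence
$$D(S|\Omega)\le D(S_1|\Omega),\qquad D(V(N)|\Omega)\le D(V(N_2)|\Omega).\tag{13}$$
This proves the required bound.

**(D)** Take $N=N_1+N_2$ and constant $\Omega$. Up to $o(n)$, Fano's inequality gives
$$nR_1\le kn-D(S_1),\qquad nR_2\le2n-D(V(N_2)),\qquad nR_3\le D(Y_3|N_3)=D(W(N)).$$
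Inequality (13) holds here too, and summing gives (12).

Combining (12) with Proposition 5(a), we obtain in every model
$$nR\le nR^*-\Delta/16+o(n).$$
Thus $C\le R^*$ always.

If $C=R^*$, choose a sequence of codes whose rates tend to $R^*$. Then $\Delta=o(n)$, and (12) gives $D(W|\Omega)\ge\theta n/4-o(n)$. By Proposition 5(b), $\mathcal M$ halts. ∎

## 5. Proof of Corollary 2

The set of non-halting machines is not recursively enumerable. We show that each proposed algorithm would enumerate it.

1. Given upper bounds converging to $C$, wait until one is below $R^*$. This happens exactly when $\mathcal M$ does not halt.

2. Suppose $C$ can be approximated within $a$ bits. Apply the algorithm to $t$ parallel copies of our channel, for $t=1,2,\dots$.

   If $\mathcal M$ halts, their capacity is at least $tR^*$. Otherwise it is at most $t(R^*-\varepsilon)$ for some $\varepsilon>0$ independent of $t$. Indeed, a code for the parallel channel is a code for the original channel, noncausal in case (A). So some estimate is below $tR^*-a$ exactly when $\mathcal M$ does not halt.

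3. The functions in a bounded formula have computable moduli of continuity. Take a finite grid such that moving any point to a nearest grid point changes each function by at most $\varepsilon$. Evaluate the functions on the grid to accuracy $\varepsilon$.

   Keep the points whose computed constraints are at least $-2\varepsilon$, and add $2\varepsilon$ to the largest computed objective. This is an upper bound on the formula's value. By compactness it converges to that value as $\varepsilon\to0$. Part 1 now applies. ∎
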